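\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\pE}{p_{\mathbb E}}
\newcommand{\sub}{\subseteq}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\nin}{\noindent}
\newcommand{\mn}{\medskip\noindent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The ``second'' Kahn--Kalai Conjecture via Bessel's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Dubroff, Kahn and Park showed that the fractional expectation threshold
$\pE^*(H)$ for $G_{n,p}$ to contain a graph $H$ exceeds the first moment bound
$\pE(H)$ by a factor $O(\log^2 n)$ at most, and by a bounded factor when
$\pE(H)<1/(3n)$. We prove both statements with one short argument, whose only
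tools are the Bessel, Markov and AM--GM inequalities. The argument loses no
logarithms: it gives $\pE^*(H)=O(\pE(H))$ for every $H$, as those authors
conjectured. With the theorem of Frankston, Kahn, Narayanan and Park, this also
yields a new proof of the ``second'' Kahn--Kalai Conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Write $N(G,F)$ for the number of \emph{copies} of a graph $F$ in a graph $G$,
that is, of subgraphs of $G$ isomorphic to $F$, and $v_F$, $e_F$ for the numbers
of vertices and edges of $F$. Set
\[
\EE_pX_F=N(K_n,F)\,p^{e_F}.
\]
For $p\le 1$ this is the expected number of copies of $F$ in the random graph
$G_{n,p}$. It will be convenient to allow $p>1$ as well.

Throughout, $H$ is a graph with at least one edge and at most $n$ vertices. Its
\emph{threshold} $p_c(H)$ is the density at which $G_{n,p}$ contains a copy of
$H$ with probability $1/2$. Its \emph{graphic} and \emph{fractional expectation
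thresholds} are
\begin{align*}
\pE(H)&=\min\{p\ge 0:\ \EE_pX_F\ge 1/2\ \ \forall F\sub H\},\\
\pE^*(H)&=\min\{p\ge 0:\ \EE_pX_F\ge N(H,F)/2\ \ \forall F\sub H\}.
\end{align*}
We have $\pE(H)\le \pE^*(H)\le p_c(H)$, the second bound by Markov's inequality.
Kahn and Kalai \cite[Conjecture 2.1]{KK} predicted that
\begin{equation}\label{KKC2}
p_c(H)=O(\pE(H)\log v_H),
\end{equation}
and this is now known as their ``second'' conjecture. The corresponding bound
for $\pE^*$ is a special case of a theorem of Frankston, Kahn, Narayanan and Park
(for this form see \cite[Theorem 1]{MNSZ} or \cite[Theorem 1.4]{DKP}).

\begin{thm}[{\cite[Theorem 1.1]{FKNP}}]\label{T.FKNP}
For some absolute constant $K$ and every $H$,
\[
p_c(H)\le K\pE^*(H)\log v_H.
\]
\end{thm}

This directs attention to the gap between $\pE$ and $\pE^*$, which is the subject
of the main result of Dubroff, Kahn and Park.

\begin{thm}[{\cite[Theorem 1.5]{DKP}}]\label{T.DKP}
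For some absolute constant $K$ and every $H$,

\mn
{\rm (a)} $\pE^*(H)<K\pE(H)\log^2 n$;

\mn
{\rm (b)} $\pE^*(H)<K\pE(H)$, provided $\pE(H)<1/(3n)$.
\end{thm}

\nin
Through Theorem~\ref{T.FKNP}, these give \eqref{KKC2} up to a factor $\log^2n$ in
general, and with no loss in the range of (b); see \cite[Theorems 1.2 and
1.3]{DKP}.

The two parts have so far had unrelated proofs. In \cite{DKP}, part (a) comes
from a decomposition into rooted extensions, with automorphisms controlled by
means of sunflowers. Part (b) comes from a reduction to connected subgraphs, a
packing bound, and Cayley's formula for forests. Tran \cite{Tran} found a much
shorter proof of (a), with $\log(2e_H)$ in place of $\log^2n$, by building a
random copy of $H$ along a chain of conditionally spread extensions. That proof
loses a factor equal to the length of the chain, so does not give (b). By
separate arguments Tran removed the loss for trees, and for graphs with average
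degree at least the logarithm of the maximum degree. OpenAI \cite{OAI.KK} then
proved \eqref{KKC2} by running a resampling argument on all levels of Tran's
chain at once; for $\pE^*$ this again leaves one logarithm.

Here we give a single short proof of both parts, in the following stronger form.

\begin{thm}\label{MT'}
For every $H$, $\ \pE^*(H)\le 2^{15}\pE(H)$.
\end{thm}

\nin
This contains Theorem~\ref{T.DKP} (with $K=2^{16}$), and together with
Theorem~\ref{T.FKNP} it gives \eqref{KKC2}. We make no other use of
Theorem~\ref{T.FKNP}. Apart from the value of the constant, Theorem~\ref{MT'} is
\cite[Conjecture~1.6]{DKP}, which as far as we know was open; see
\cite{DKP2,Tran} for special cases. (The recent proof of Talagrand's conjecture
\cite{OAI.T,FP} compares $\pE^*$ with the abstract expectation threshold, which
lies between $\pE$ and $\pE^*$, and gives no bound in terms of $\pE$.)

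\medskip

Following \cite{DKP}, we call $H$ \emph{$q$-sparse} if $\EE_qX_I\ge 1$ for all
$I\sub H$, and prove the result as a counting statement.

\begin{thm}\label{MT}
If $H$ is $q$-sparse and $p=2^{14}q$, then
\[
N(H,F)<2\,\EE_pX_F\quad\forall F\sub H.
\]
\end{thm}

\nin
Theorem~\ref{MT'} follows because $H$ is $2\pE(H)$-sparse. When $F$ has an edge,
doubling $p$ absorbs the factor $2$, and we obtain the inequality of
\cite[Conjecture 1.7 and Theorem 1.8]{DKP}.

\medskip

Section~\ref{sec.prelim} outlines the argument, identifies the ideas it borrows,
and records a consequence of Bessel's inequality. Section~\ref{sec.MT} derives
Theorem~\ref{MT} from one lemma, which is proved in Section~\ref{sec.lem}.

\subsection*{Usage}
Logarithms are to base $2$, and empty products equal $1$. From now on $H$ is a
fixed $q$-sparse subgraph of $K_n$, and $h=e_H$. The letter $x$ always denotes an
edge of $K_n$, and permutations of $V(K_n)$ act on edges in the natural way. The
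constants are chosen for ease of arithmetic.

\section{Proof preview and preliminaries}\label{sec.prelim}

\subsection*{Labelings}
For integers $d\ge 0$ let
\[
\pi_d=\min\{1,\,64^{d+1}q\},
\]
and let $m$ be the first $d$ with $\pi_d=1$. A \emph{labeling} $y=(y_x)$ assigns
a \emph{label} from $\{0,\dots,m\}$ to each edge of $K_n$. All probabilities
below refer to the random labeling $Y$ whose entries are independent, with
\[
\pr(Y_x\le d)=\pi_d\qquad(0\le d\le m).
\]
An event (a set of labelings) is \emph{symmetric} if it is invariant under all
permutations of $V(K_n)$.

\subsection*{Sketch}
We count the copies of $F$ in $K_n$, weighting each by a factor that decays
exponentially in the sum of its labels. The event that this count is less than
twice its mean is symmetric and has probability at least $1/2$. The main point,
Lemma~\ref{L.light}, is that any such event contains a labeling whose labels on
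$H$ are small on average. For that labeling the copies of $F$ in $H$ already
contribute $N(H,F)2^{-O(e_F)}$ to the count, and the theorem follows.

This outer argument is adapted from OpenAI's proof of Talagrand's conjecture
\cite{OAI.T}, which builds on the multiscale approach of Pham \cite{Pham}. In
particular the geometric labels and the weighted count come from there, and the
use of initial segments and summation by parts appears in the version of Fischer
and Person \cite[Lemmas 3.6 and 4.3]{FP}.

What is new is Lemma~\ref{L.light} and its proof, a telescoping identity that
takes the place of the minimal fragment arguments in those papers. The idea of
testing an indicator against signed products and then appealing to orthogonality
comes from recent work on Talagrand's discrete convexity problems
\cite{Li,PT,OAI.DC}.

\subsection*{A small point}
Sparseness is used only in the next proposition. It is a form of the familiar
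fact that a symmetric function has small Fourier coefficients on sets with large
orbits (see Bourgain and Kalai \cite{BK} or Friedgut \cite{Friedgut}). For a real
function $g$ on $\{0,\dots,m\}$, put
\[
c(g)=|\EE g(Y_x)|+\sqrt{q\Var g(Y_x)}.
\]

\begin{prop}\label{P.Bessel}
If $A$ is symmetric and $S\sub E(H)$, then for any real functions $f_x$
$(x\in S)$,
\[
\Big|\EE\Big[\one_A\prod_{x\in S}f_x(Y_x)\Big]\Big|\le\prod_{x\in S}c(f_x).
\]
\end{prop}

\begin{proof}
Suppose first that each $f_x(Y_x)$ has mean zero. For a permutation $\sigma$ of
$V(K_n)$, let $\xi_\sigma=\prod_{x\in S}f_x(Y_{\sigma x})$. Each $\xi_\sigma$ has
second moment $V:=\prod_{x\in S}\Var f_x(Y_x)$, and $b:=\EE[\one_A\xi_\sigma]$
does not depend on $\sigma$, since $A$ is symmetric. If $\sigma S\ne\tau S$, then
$\EE[\xi_\sigma\xi_\tau]=0$, because an edge of $\sigma S\setminus\tau S$
contributes a factor of mean zero that is independent of the other factors.

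As $H$ is $q$-sparse, there are at least $q^{-|S|}$ different sets $\sigma S$.
Choosing one $\sigma$ for each and applying Bessel's inequality to $\one_A$, we
get
\[
q^{-|S|}b^2\le V\,\pr(A)\le V,
\]
which is the stated bound.

In general, write each $f_x$ as its mean plus a function of mean zero, expand the
product, and apply the case just proved to each subset of $S$.
\end{proof}

\section{Proof of Theorem~\ref{MT}}\label{sec.MT}

Call a sequence of labels $(d_1,\dots,d_k)$ \emph{light} if
$d_1+\dots+d_i\le i$ for every $i\le k$.

\begin{lem}\label{L.light}
Let $x_1,\dots,x_h$ be any ordering of $E(H)$. Every symmetric event $A$ with
$\pr(A)\ge 1/2$ contains a labeling $y$ for which $(y_{x_1},\dots,y_{x_h})$ is
light.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{MT}, given Lemma~\ref{L.light}]
Fix $F\sub H$, and for a labeling $y$ let
\[
Z(y)=\sum_{F'}\ \prod_{x\in E(F')}128^{-y_x},
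\]
where $F'$ runs over the copies of $F$ in $K_n$. Since
$\EE\,128^{-Y_x}\le\sum_{d\ge0}64^{d+1}q\cdot128^{-d}=128q$, Markov's inequality
shows that the symmetric event
\[
A=\{y:\ Z(y)<2N(K_n,F)(128q)^{e_F}\}
\]
has probability at least $1/2$.

Order $E(H)$ as $x_1,\dots,x_h$ so that $\lambda_1\ge\dots\ge\lambda_h$, where
$\lambda_i$ is the fraction of the copies of $F$ in $H$ that contain $x_i$, and
set $\lambda_{h+1}=0$. For the $y\in A$ given by Lemma~\ref{L.light},
\[
\sum_{i=1}^h\lambda_iy_{x_i}
=\sum_{i=1}^h(\lambda_i-\lambda_{i+1})(y_{x_1}+\dots+y_{x_i})
\le\sum_{i=1}^h(\lambda_i-\lambda_{i+1})\,i
=\sum_{i=1}^h\lambda_i=e_F.
\]
The left side is the average of $\sum_{x\in E(F')}y_x$ over the copies $F'$ of
$F$ in $H$. Keeping only these copies in $Z(y)$ and using the AM--GM inequality,
we find
\[
N(H,F)\,128^{-e_F}\le Z(y)<2N(K_n,F)(128q)^{e_F}.
\]
As $128^2=2^{14}$, this is the theorem.
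\end{proof}

\section{Proof of Lemma~\ref{L.light}}\label{sec.lem}

For labels $d$ and $t$, let $u_d(t)=\one_{\{t\le d\}}/\pi_d$. Put $g_0=u_0$, and
$g_d=u_d-u_{d-1}$ for $1\le d\le m$. Then
\begin{equation}\label{g.props}
g_0+\dots+g_m=1,\qquad\text{and}\qquad g_d(t)=0\ \text{ for }t>d.
\end{equation}
The variable $g_0(Y_x)$ has mean $1$ and variance $1/\pi_0-1\le 1/(64q)$. For
$1\le d\le m$, the variable $g_d(Y_x)$ has mean $0$ and variance
$1/\pi_{d-1}-1/\pi_d\le 1/(64^dq)$. Thus $c(g_0)\le 9/8$ and $c(g_d)\le 8^{-d}$
for $d\ge1$, so
\begin{equation}\label{g.sum}
\sum_{d=0}^m4^dc(g_d)\le\frac{17}{8}.
\end{equation}

We now multiply out $1=\prod_{i}\sum_d g_d(Y_{x_i})$ one factor at a time, and
stop expanding a term as soon as its sequence of indices ceases to be light. To
be precise, for a sequence of labels $\dd=(d_1,\dots,d_i)$ with $i\le h$, let
\[
G_\dd=g_{d_1}(Y_{x_1})\cdots g_{d_i}(Y_{x_i}).
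\]
Let $L_i$ be the set of light sequences of length $i$ (so $L_0$ consists of the
empty sequence). Let $B_i$ be the set of sequences of length $i$ that extend a
member of $L_{i-1}$ but are not light. The first part of \eqref{g.props} gives
$\sum_{L_{i-1}}G_\dd=\sum_{L_i}G_\dd+\sum_{B_i}G_\dd$, and hence
\begin{equation}\label{identity}
1=\sum_{\dd\in L_h}G_\dd+\sum_{i=1}^h\sum_{\dd\in B_i}G_\dd.
\end{equation}

If $\dd\in L_h$ and $G_\dd\neq0$, then $Y_{x_j}\le d_j$ for all $j$ by the second
part of \eqref{g.props}, so $(Y_{x_1},\dots,Y_{x_h})$ is light. Therefore, if the
lemma fails for $A$, the first sum in \eqref{identity} vanishes on $A$. Multiply
\eqref{identity} by $\one_A$, take expectations, and apply
Proposition~\ref{P.Bessel} to each remaining term. Since $d_1+\dots+d_i\ge i+1$
for $\dd\in B_i$, we obtain, using \eqref{g.sum},
\[
\pr(A)\le\sum_{i=1}^h\sum_{\dd\in B_i}\prod_{j=1}^ic(g_{d_j})
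\le\sum_{i=1}^h4^{-i-1}\Big(\sum_{d=0}^m4^dc(g_d)\Big)^i
\le\frac14\sum_{i\ge1}\Big(\frac{17}{32}\Big)^i=\frac{17}{60}.
\]
This contradicts $\pr(A)\ge1/2$. \qed

\end{document}
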